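\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.3in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{oprob}[thm]{Open Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\ft}{\mathfrak t}
\newcommand{\tC}{\widetilde C}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Der}{Der}

\begin{document}

\title{$\delta$-regularity of Hitchin fibrations for reductive groups\\ over fields of positive characteristic}
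\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $C$ be a curve of genus $g$ in characteristic $p$, let $D$ be a line bundle on $C$, and let $G$ be a reductive group with Coxeter number $h$. We prove that the Hitchin fibration is $\delta$-regular if $p>h$ and $\deg D\geq 2g$. This settles a question left open in Ng\^o's proof of the fundamental lemma, and it gives his full support theorem in positive characteristic. The proof is a study of non-separability: the generic point of a stratum is defined over a nonperfect field, over which its branch points need not be defined. Under explicit further conditions we also treat the canonical bundle, and all primes not dividing the order of the Weyl group. For $GL_n$ we show that the bound $p>n$ is optimal over the locus of reduced spectral curves.
\end{abstract}

\section{Introduction}
Let $k$ be an algebraically closed field of characteristic $p>0$. Let $C/k$ be a smooth connected projective curve of genus $g$, and let $D$ be a line bundle on $C$ of degree $d\geq 0$. Let $G/k$ be connected reductive of rank $r$, with root system $\Phi\neq\emptyset$ and Weyl group $W$. We write $h$ for the largest Coxeter number of a component of $\Phi$. We allow $G$ to be twisted by an \'etale torsor over $C$ under a finite group $\Theta$ of pinned automorphisms. Except in Theorem~\ref{GLn}, we assume that $p$ does not divide $|W||\Theta|$.

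Let $\cA$ be the base of the Hitchin fibration for $(G,C,D)$, and let $\cA^\heartsuit$ be its generically regular semisimple locus. Ng\^o~\cite[Sec.~4.9]{Ngo} attaches to each geometric point $a$ of $\cA^\heartsuit$ an integer $\delta(a)$, which measures the affine part of the Picard stack acting on the fibre over $a$; see~\eqref{delta} for a formula. If $G=GL_n$, it is the $\delta$-invariant of the spectral curve. We recall his notion of regularity.

\begin{defn}
For an irreducible subvariety $Z$ of $\cA^\heartsuit$, let $\delta(Z)$ be the value of $\delta$ at the geometric generic point of $Z$. The Hitchin fibration is \emph{$\delta$-regular} over a subset of $\cA^\heartsuit$ if $\codim Z\geq\delta(Z)$ for every $Z$ whose generic point lies in that subset.
\end{defn}

This inequality is the geometric input to the support theorem. In characteristic zero it holds for $d>2g-2$. Ng\^o needed it in characteristic $p$, where it was left open~\cite[Sec.~5.7]{Ngo}. He used instead a weaker statement~\cite[Prop.~5.7.2]{Ngo}, based on~\cite{GKM}: for each fixed value of $\delta$, the inequality holds once $d$ is large in terms of that value. As far as we know, this has remained the best general result, and for a given $D$ it says nothing about the deep strata. For $G=GL_n$ and $C=\mathbb P^1$, the inequality for integral spectral curves is a case of Tyomkin's bound for curves on toric surfaces~\cite{Tyomkin}. For $GL_n$ in higher genus, the full support theorem of Chaudouard and Laumon~\cite{CL} rests on the characteristic zero inequality. We prove:

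\begin{thm}\label{main}
Suppose that $p>h$ and $d\geq 2g$. Then the Hitchin fibration is $\delta$-regular over $\cA^\heartsuit$.
\end{thm}

In~\cite{Ngo} one has $p>2h$, and $D$ is a square of degree greater than $2g-2$. So Theorem~\ref{main} answers the question throughout that setting, and Proposition~\ref{support} draws the expected conclusion about supports. The two degrees just below $2g$ can be reached at the cost of a larger bound on $p$, which still depends only on $G$.

\begin{thm}\label{canonical}
Suppose that $p>(2r-1)h$. If $d=2g-1$, the Hitchin fibration is $\delta$-regular over $\cA^\heartsuit$. If $D=\omega_C$, it is $\delta$-regular over the anisotropic locus.
\end{thm}

Our setting has a parallel in Uchiyama's work on complete reducibility over nonperfect fields~\cite{Uchiyama}, which builds on~\cite[Sec.~7]{BMRT}. He starts from a \emph{non-separable} action, in which a unipotent parameter acts trivially to first order and so enters only through its $p$-th power. Giving this parameter the value $\sqrt[p]{t}$ produces a subgroup which is defined over a separably closed field $F$, although the unique proper parabolic subgroup containing it is not. A similar situation arises here with $F$ the separable closure of $k(Z)$. The generic point of $Z$ takes the place of the subgroup, and the branch points of its cameral cover take the place of the parabolic subgroup.

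\begin{defn}\label{nonsep}
Let $F/k$ be separably closed and let $a\in\cA^\heartsuit(F)$. A branch point $x\in C(\bar F)$ of the normalized cameral cover of $a$ is \emph{non-separable} if $x\notin C(F)$.
\end{defn}

Such points occur for every odd $p$ (Example~\ref{cusp}), and they are the only obstruction to the characteristic zero argument (Proposition~\ref{separable}). Each of them may add one parameter to $Z$. On the other hand, since $a$ is $F$-defined, each of them uses up at least $p$ zeros of the discriminant. Theorems~\ref{main} and~\ref{canonical} follow by weighing these two effects; the estimates needed for this have no counterpart in~\cite{Uchiyama}. A second argument undoes the $p$-th power with the Cartier operator, and it removes the Coxeter number from the hypotheses.

\begin{thm}\label{cartier}
Suppose that $(p-1)(d-2g+1)\geq 2g$; this holds if $d\geq 3g-1$. Then the Hitchin fibration is $\delta$-regular over $\cA^\heartsuit$.
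\end{thm}

For $GL_n$, the invariant $\delta$ makes sense for every reduced spectral curve and every $p$. In small characteristic, extracting a $p$-th root gives actual counterexamples.

\begin{thm}\label{GLn}
Let $G=GL_n$ be split, with $n\geq2$, and let $p$ be any prime. Suppose that $g\geq 2$ and $d\geq 2g$. Then $\codim Z\geq\delta(Z)$ holds for all irreducible families $Z$ of reduced spectral curves if and only if $p>n$.
\end{thm}

Our results leave a bounded range of characteristics and degrees undecided.

\begin{oprob}
Do Theorems~\ref{main} and~\ref{canonical} hold for every $p$ not dividing $|W||\Theta|$?
\end{oprob}

Section~2 fixes notation and collects three lemmas. Section~3 analyses non-separable branch points. Theorems~\ref{main} and~\ref{canonical} are proved in Section~4, and Theorem~\ref{cartier} in Section~5. Section~6 contains the proof of Theorem~\ref{GLn} and the application to supports.

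\section{Preliminaries}
Our reference for the Hitchin base is~\cite[Secs.~1 and~4]{Ngo}. Let $T$ be the maximal torus of the pinning. Set $\ft:=X_*(T)\otimes k$ and $\Gamma:=W\rtimes\Theta$, and let $C'\to C$ be the given $\Theta$-torsor. We identify a root with the linear form that it induces on $\ft$.

The algebra $k[\ft]^W$ is polynomial, on homogeneous generators whose degrees add up to $r+|\Phi|/2$. We choose generators spanning a $\Theta$-stable subspace. Twisting $\ft/W$ by $C'$ and $D$ then gives a vector bundle $\mathfrak c_D$ on $C$, and $\cA$ is the affine space $H^0(C,\mathfrak c_D)$. By Riemann--Roch,
\begin{equation}\label{dimA}
\dim\cA\geq (r+|\Phi|/2)\,d+r(1-g).
\end{equation}

Let $a\in\cA(K)$ for a field $K/k$. The \emph{cameral cover} of $a$ is the pull-back along $a$ of the quotient map from the total space of $\ft\otimes D$ over $C'$ to $\mathfrak c_D$. It carries a tautological $\Gamma$-equivariant section $s$ of the pull-back of $\ft\otimes D$. The product $\prod_{\alpha\in\Phi}\alpha(s)$ descends to the \emph{discriminant} $\Delta(a)\in H^0(C_K,D^{|\Phi|})$. Away from its zeros the cameral cover is a $\Gamma$-torsor, and $\cA^\heartsuit$ is defined by $\Delta(a)\neq0$.

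Now let $K$ be algebraically closed and $a\in\cA^\heartsuit(K)$. Let $\pi:\tC\to C_K$ be the normalization of the cameral cover. It is a tame $\Gamma$-cover, possibly disconnected. For $x\in C(K)$, let $w_x\in W$ generate the inertia group of a point over $x$, and put
\[
c_x:=r-\dim\ft^{w_x},\qquad c:=\sum_x c_x .
\]
Thus $c_x\geq1$ exactly when $x$ is a branch point. By~\cite[Sec.~4.9]{Ngo},
\begin{equation}\label{delta}
\delta(a)=\tfrac12\bigl(|\Phi|\,d-c\bigr).
\end{equation}
The point $a$ is \emph{anisotropic} if the stabilizer in $\Gamma$ of a component of $\tC$ fixes no nonzero vector of $\ft$.

At a point of $\tC$ over $x$, we normalize the valuation $\val$ so that a uniformizer of $C_K$ at $x$ has valuation $1$. The valuation of a $\ft$-valued section is the least valuation of its coordinates. Let $E$ be the space of $\Gamma$-equivariant rational sections of $\ft\otimes\pi^*D$. It has dimension $r$ over $K(C)$. Let $\cV$ be the vector bundle on $C_K$ whose local sections are the $\sigma\in E$ with $\val\sigma>-1$. Equivalently,
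\begin{equation}\label{Vforms}
\cV=\pi_*\bigl(\ft\otimes\omega_{\tC}\otimes\pi^*N\bigr)^\Gamma,\qquad\text{where } N:=D\otimes\omega_C^{-1}.
\end{equation}

\begin{lem}\label{V}
\begin{enumerate}
\item Over $x$, the exterior product of any local sections of $\cV$ has valuation at least $-c_x/2$.
\item $\chi(\cV)=r(d+1-g)+c/2\leq\dim\cA-\delta(a)$.
\item $H^1(\cV)=0$ if $d>2g-2$, or if $D=\omega_C$ and $a$ is anisotropic.
\end{enumerate}
\end{lem}
\begin{proof}
Let $y$ be a uniformizer at $x$, and let $\xi_1,\dots,\xi_r$ be an eigenbasis of $\ft$ for $w_x$. After trivializing $D$, the completed stalk of $\cV$ has a basis $y^{-\beta_j}\xi_j$ with $0\leq\beta_j<1$. Exactly $c_x$ of the $\beta_j$ are nonzero. Since $w_x$ acts on the lattice $X_*(T)$, its eigenvalues are stable under inversion, so $\sum_j\beta_j=c_x/2$. This gives (1), and it shows that $\deg\cV=rd+c/2$. Now (2) follows from~\eqref{dimA} and~\eqref{delta}.

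As $|\Gamma|$ is prime to $p$, Serre duality and~\eqref{Vforms} identify the dual of $H^1(\cV)$ with $H^0(\tC,\ft^*\otimes\pi^*N^{-1})^\Gamma$. This space is zero in both cases of (3).
\end{proof}

The next lemma is a consequence of Clifford's theorem for semistable bundles~\cite[Thm.~2.1]{BGN}; see~\cite{LL} for a similar use of that theorem. We include the argument, to make clear that it works in every characteristic.

\begin{lem}\label{clifford}
Let $\cF$ be a vector bundle of rank $r$ on $C_K$. Then there are subbundles $\cF_1\subseteq\cF_0\subseteq\cF$ such that, with $\rho$ the rank of $\cF_1$,
\[
h^0(\cF)\leq\tfrac12(\deg\cF_0+\deg\cF_1)+\rho(1-g)+(r-\rho).
\]
\end{lem}
\begin{proof}
We first claim that a semistable bundle $\cM$ of rank $n$ and slope $\mu\in[0,2g-2]$ satisfies $h^0(\cM)\leq\frac12\deg\cM+n$. If $h^0(\cM)$ or $h^1(\cM)$ vanishes, this follows from Riemann--Roch, so assume that neither does. For $n=1$ it is Clifford's theorem.

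For $n>1$, let $\cM_1$ be a proper nonzero subbundle of maximal slope $\mu_1$. It is semistable, and $0\leq\mu_1\leq\mu$ because $\cM$ has a section. Let $\cM_2:=\cM/\cM_1$, of rank $n_2$. Its slope is at least $\mu$, and its proper subbundles have slope at most $\mu_1$, so it is semistable. The kernel of a nonzero map $\cM\to\omega_C$ shows that $\deg\cM\leq(n-1)\mu_1+2g-2$. Hence
\[
\deg\cM_2\leq(n_2-1)\mu_1+2g-2\leq n_2(2g-2).
\]
The claim follows by induction, applied to $\cM_1$ and $\cM_2$.

Let $\cF_0$ be the part of the Harder--Narasimhan filtration of $\cF$ with slopes $\geq0$, and let $\cF_1$ be the part of $\cF_0$ with slopes $>2g-2$. Then $h^0(\cF/\cF_0)=0$ and $h^0(\cF_1)=\deg\cF_1+\rho(1-g)$. Apply the claim to the graded pieces of $\cF_0/\cF_1$ and add.
\end{proof}

\begin{lem}\label{roots}
Let $n_\alpha\geq0$ be real numbers indexed by $\Phi$. Then there is a set $B\subset\Phi$, linearly independent in $\ft^*$, with $\sum_{\alpha\in B}n_\alpha\geq\frac1h\sum_{\alpha\in\Phi}n_\alpha$.
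\end{lem}
\begin{proof}
Let $\Psi$ be a component of $\Phi$, with Coxeter number $h'\leq h$. By~\cite[Ch.~VI, \S1, Prop.~33]{Bourbaki}, the orbits of a Coxeter element on $\Psi$ all have $h'$ elements, and some basis of $\mathbb Z\Psi$ is a system of representatives for them. So $\Psi$ is a disjoint union of $h'$ bases of $\mathbb Z\Psi$. In each component choose the basis on which the sum of the $n_\alpha$ is largest, and let $B$ be their union. Then $B$ is a basis of $\mathbb Z\Phi$ satisfying the inequality. It is independent in $\ft^*$ because the determinant of the Cartan matrix divides $|W|$, and so is prime to $p$.
\end{proof}

\section{General results}
Until the end of Section~5, we fix an irreducible subvariety $Z$ of $\cA^\heartsuit$ of dimension $m$. Let $F$ be a separable closure of $k(Z)$, and let $a\in\cA^\heartsuit(F)$ be the generic point of $Z$. We use the notation of Section~2 with $K=\bar F$. By Lemma~\ref{V}(2), in order to prove $\codim Z\geq\delta(Z)$ it suffices to show that
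\begin{equation}\label{goal}
m\leq\chi(\cV).
\end{equation}

\subsection{Derivations of the generic point}
Since $k$ is perfect, $\Der_k(F)$ has dimension $m$ over $F$. A derivation $\eta\in\Der_k(F)$ acts on $\cO_C\otimes_kF$ through the second factor. It extends uniquely to the generic fibre of the cameral cover over $F$, which is an \'etale $F(C)$-algebra, and this extension commutes with $\Gamma$. As $\ft$ and $D$ are defined over $k$, we obtain an $F$-defined element $\eta s\in E$. Put
\[
\cT:=\Der_k(F)\otimes_F\bar F .
\]
We extend $\eta s$, and all other expressions which are linear in $\eta$, to $\eta\in\cT$.

\begin{lem}\label{injective}
The $\bar F$-linear map $\cT\to E$, $\eta\mapsto\eta s$, is injective.
\end{lem}
\begin{proof}
The map is defined over $F$, so we may take $\eta\in\Der_k(F)$. If $\eta s=0$, then $\eta$ kills every $W$-invariant polynomial in $s$. So it kills the coordinates of $a\in\cA\otimes_kF$. These generate $k(Z)$, and $F/k(Z)$ is separable algebraic. Hence $\eta=0$.
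\end{proof}

\subsection{Non-separable branch points}
Let $x\in C(\bar F)$, and let $\cO_x$ be the completed local ring of $C_F$ at the closed point under $x$. Its residue field is purely inseparable over $F$, of degree $q_x$ say. So $q_x$ is a power of $p$, and $q_x=1$ exactly when $x\in C(F)$. Near $x$, choose an \'etale coordinate $z$ and a trivialization of $D$, both defined over $k$. Since $z$ is \'etale, the residue field is $F(z(x))$. Put
\[
t_x:=z(x)^{q_x}\in F,\qquad y:=z-z(x),\qquad \varpi:=z^{q_x}-t_x=y^{q_x}.
\]
Then $\varpi$ is a uniformizer of $\cO_x$, while $y$ is a uniformizer of $C_{\bar F}$ at $x$. We have $\cO_x\subset\bar F[[y]]$.

The residue field of $\cO_x$ is separably closed and $p\nmid|\Gamma|$. So each completed local ring over $x$ of the normalization of the cameral cover \emph{over $F$} is $\cO_x[\varpi^{1/e}]$, for some $e$ prime to $p$. Since $e$ is prime to $q_x$, the corresponding local field of $\tC$ is $\bar F((y^{1/e}))$. In particular $e>1$ exactly when $x$ is a branch point. Fix a point over $x$, and an eigenbasis $\xi_1,\dots,\xi_r$ of $\ft$ for its inertia group. The section $s$ is integral, $F$-defined and equivariant, so
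\[
s=\sum_j\sigma_j\,\varpi^{b_j}\xi_j\qquad\text{with }\sigma_j\in\cO_x,\quad b_j\in\tfrac1e\mathbb Z\cap[0,1).
\]
Every $\eta\in\Der_k(F)$ acts continuously on $\cO_x$, and $\eta\varpi=-\eta(t_x)$. Therefore
\begin{equation}\label{derivative}
\eta s=\sum_j\Bigl(\eta(\sigma_j)\,\varpi^{b_j}-b_j\,\eta(t_x)\,\sigma_j\,\varpi^{b_j-1}\Bigr)\xi_j ,
\end{equation}
where the coefficient $b_j$ is read in $k$.

\begin{lem}\label{local}
Let $\eta\in\cT$. At every point of $\tC$ over $x$ the following hold.
\begin{enumerate}
\item $\val(\eta s)>-q_x$. If $x$ is not a branch point, then $\val(\eta s)\geq0$.
\item If $\eta(t_x)=0$, then $\val\lambda(\eta s)\geq\val\lambda(s)$ for all $\lambda\in\ft^*$.
\item If $x$ is a branch point, then $\ord_x\Delta(a)\geq q_x$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) is immediate from~\eqref{derivative}. For (2) we may take $\eta\in\Der_k(F)$. Then $\eta$ preserves $\cO_x[\varpi^{1/e}]$ and kills its uniformizer $\varpi^{1/e}$, so it does not lower valuations. For (3), the section $\Delta(a)$ is $F$-defined and vanishes at $x$, so it is divisible by $\varpi=y^{q_x}$.
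\end{proof}

We can now recover the characteristic zero argument, which is a form of the classical bound for Severi varieties~\cite{AC},~\cite{DH}.

\begin{prop}\label{separable}
If $a$ has no non-separable branch point, then $m\leq h^0(\cV)$.
\end{prop}
\begin{proof}
By Lemma~\ref{local}(1), $\eta s\in H^0(\cV)$ for all $\eta\in\cT$. Apply Lemma~\ref{injective}.
\end{proof}

This argument breaks down for every odd $p$, as the next example shows; compare~\cite[Sec.~4]{Uchiyama}.

\begin{example}\label{cusp}
Let $G=SL_2$, $C=\mathbb P^1$ and $2d>p$. Then $\cA$ is the space of polynomials in $z$ of degree at most $2d$, and the cameral cover is $s^2=a$. The additive group acts on $\cA$ by $u(b)\cdot a(z)=a(z-b)$. The stabilizer of $z^p$ is $\alpha_p$, so the orbit map of $z^p$ is not separable. Consequently
\[
a:=u(\sqrt[p]{t})\cdot z^p=z^p-t
\]
is defined over $F:=k(t)_s$, although $u(\sqrt[p]{t})$ is not. The affine curve $s^2=z^p-t$ is regular over $F$, but it is singular over $\bar F$ at the non-separable branch point $z=\sqrt[p]{t}$. (This is the genus change studied by Tate~\cite{Tate}.) At that point $\partial_ts=-1/(2s)$ has valuation $-p/2$, so it is not a section of $\cV$.
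\end{example}

\section{Proofs of Theorems~\ref{main} and~\ref{canonical}}
Let $I$ be the set of non-separable branch points of $a$, and set $c':=\sum_{x\notin I}c_x$. Then $c'\leq c-|I|$. Let $\cF\subseteq\cV$ be the subsheaf of those $\sigma$ which satisfy
\[
\val\sigma\geq0\qquad\text{and}\qquad\val\alpha(\sigma)\geq\val\alpha(s)\quad\text{for all }\alpha\in\Phi
\]
at every point of $\tC$ over $I$. It is a vector bundle of rank $r$.

\begin{lem}\label{upper}
$m\leq|I|+h^0(\cF)$.
\end{lem}
\begin{proof}
The $\eta\in\cT$ with $\eta(t_x)=0$ for all $x\in I$ form a subspace of codimension at most $|I|$. For such $\eta$ we have $\eta s\in H^0(\cF)$: use Lemma~\ref{local}(2) at the points of $I$, and Lemma~\ref{local}(1) at all other points. Now apply Lemma~\ref{injective}.
\end{proof}

\begin{lem}\label{degrees}
Let $\cM\subseteq\cF$ be a subsheaf of rank $\rho$, possibly zero. Then
\[
\deg\cM\leq\rho d+\frac{c'}2\qquad\text{and}\qquad\deg\cM\leq rd+\frac{c'}2-\frac{p\,|I|}h .
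\]
\end{lem}
\begin{proof}
Let $\tC_0$ be a component of $\tC$, and let $\pi_0:\tC_0\to C_{\bar F}$ have degree $n$. For $\alpha\in\Phi$, let $n_\alpha$ be $1/n$ times the number of zeros of $\alpha(s)$ on $\tC_0$ lying over $I$, counted with multiplicity. Since $\alpha(s)$ is a nonzero section of $\pi_0^*D$, we have $0\leq n_\alpha\leq d$. By Lemma~\ref{local}(3),
\[
\sum_{\alpha\in\Phi}n_\alpha=\sum_{x\in I}\ord_x\Delta(a)\geq p\,|I|.
\]
Take $B$ as in Lemma~\ref{roots} and extend it to a basis $\lambda_1,\dots,\lambda_r$ of $\ft^*$. Set $n_j:=n_{\lambda_j}$ if $\lambda_j\in B$, and $n_j:=0$ otherwise. Then
\begin{equation}\label{weights}
0\leq n_j\leq d\qquad\text{and}\qquad\sum_{j=1}^rn_j\geq\frac{p\,|I|}h .
\end{equation}

The generic fibre of $\pi_0^*\cM$ is a $\rho$-dimensional subspace of that of $\ft\otimes\pi_0^*D$. So there is a set $J$ of $\rho$ indices such that the $\lambda_j$ with $j\in J$ are independent on it. Their exterior product is a nonzero rational section of $\pi_0^*(D^\rho\otimes\det\cM^{-1})$. Over a point $x\notin I$, its valuation is at least $-c_x/2$ by Lemma~\ref{V}(1). Over $I$, the definition of $\cF$ shows that its valuation is at least the sum of the $\val\lambda_j(s)$ with $j\in J$ and $\lambda_j\in B$. Summing over $\tC_0$ and dividing by $n$, we get
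\[
\rho d-\deg\cM\geq\sum_{j\in J}n_j-\frac{c'}2,
\qquad\text{that is,}\qquad
\deg\cM\leq\frac{c'}2+\sum_{j\in J}(d-n_j).
\]
By~\eqref{weights}, the last sum is at most $\rho d$. It is also at most $\sum_{j=1}^r(d-n_j)\leq rd-p|I|/h$.
\end{proof}

\begin{prop}\label{estimate}
We have
\[
m\leq\chi(\cV)-\frac{|I|}2\Bigl(\frac ph-1\Bigr)+r\max\Bigl(0,\,g-\frac d2\Bigr).
\]
\end{prop}
\begin{proof}
Take $\cF_0$, $\cF_1$ and $\rho$ as in Lemma~\ref{clifford}. Apply the first bound of Lemma~\ref{degrees} to $\cF_1$, and the second to $\cF_0$. This gives
\begin{align*}
h^0(\cF)&\leq\frac{(r+\rho)d}2+\frac{c'}2-\frac{p\,|I|}{2h}+\rho(1-g)+(r-\rho)\\
&=r(d+1-g)+\frac{c'}2-\frac{p\,|I|}{2h}+(r-\rho)\Bigl(g-\frac d2\Bigr).
\end{align*}
Now use Lemma~\ref{upper}, the inequality $c'\leq c-|I|$, and the value of $\chi(\cV)$ in Lemma~\ref{V}(2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
If $d\geq2g$ and $p>h$, then Proposition~\ref{estimate} gives~\eqref{goal}.
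\end{proof}

\begin{proof}[Proof of Theorem~\ref{canonical}]
In both cases $H^1(\cV)=0$ by Lemma~\ref{V}(3). So if $I$ is empty, \eqref{goal} follows from Proposition~\ref{separable}. Suppose that $|I|\geq1$. We have $g-d/2\leq1$ and $\frac12(p/h-1)>r-1$. Hence Proposition~\ref{estimate} gives $m<\chi(\cV)+1$, which is~\eqref{goal}.
\end{proof}

\begin{rem}
Under the hypotheses of Theorem~\ref{main} we have proved that
\[
\codim Z\geq\delta(Z)+\tfrac12|I|\,(p/h-1).
\]
In particular, if $\codim Z=\delta(Z)$, then all branch points of the generic point of $Z$ are defined over the separable closure of $k(Z)$.
\end{rem}

\section{Proof of Theorem~\ref{cartier}}
The hypothesis implies $d>2g-2$, so by Lemma~\ref{V}(3) it is enough to show that $m\leq h^0(\cV)$. Although $\eta s$ may have poles which are too deep for $\cV$, these poles come from $p$-th powers. We use the Cartier operator to take their roots.

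For $x\in C(\bar F)$, let $J_x$ be the set of $j$ for which $b_j\sigma_j$ is a unit of $\cO_x$, in the notation of~\eqref{derivative}. Call $x$ \emph{active} if $J_x\neq\emptyset$. Active points are branch points, so there are finitely many. If $j\notin J_x$, then $\varpi$ divides $b_j\sigma_j$. Thus~\eqref{derivative} takes the form
\begin{equation}\label{polar}
\eta s=\sum_j\sigma'_j\,\varpi^{b_j}\xi_j-\eta(t_x)\sum_{j\in J_x}b_j\sigma_j\,\varpi^{b_j-1}\xi_j ,\qquad\sigma_j'\in\bar F[[y]].
\end{equation}
For $q=1,p,p^2,\dots$ define
\begin{align*}
\cT_q&:=\{\eta\in\cT\mid\eta(t_x)=0\text{ for all active }x\text{ with }q_x>q\},\\
U_q&:=\{\sigma\in H^0(\cV)\mid\val\sigma\geq0\text{ over all active }x\text{ with }q_x>q\}.
\end{align*}
These are increasing filtrations which exhaust $\cT$ and $H^0(\cV)$. By~\eqref{polar} and Lemma~\ref{injective}, the map $\eta\mapsto\eta s$ embeds $\cT_1$ in $U_1$. So Theorem~\ref{cartier} follows from the next proposition.

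\begin{prop}
For every $q=p^f>1$ we have $\dim\cT_q/\cT_{q/p}\leq\dim U_q/U_{q/p}$.
\end{prop}
\begin{proof}
Let $\cC$ be the Cartier operator on the rational $1$-forms of $\tC$ over the perfect field $\bar F$. It is additive, commutes with $\Gamma$ and with separable pull-back, and preserves regularity at each point. It satisfies $\cC(\phi^p\omega)=\phi\,\cC(\omega)$, and
\[
\cC^f\Bigl(\sum_i\gamma_iy^i\,dy\Bigr)=\sum_i\gamma_{qi+q-1}^{1/q}\,y^i\,dy .
\]
So $\cC^f$ induces an operator from forms with values in $\pi^*N^q$ to forms with values in $\pi^*N$. We let it act on $\ft$-valued forms through the $\mathbb F_p$-structure $X_*(T)\otimes\mathbb F_p$. Write $\xi\mapsto\xi^{1/q}$ for the corresponding $q^{-1}$-linear bijection of $\ft$. Since $D=\omega_C\otimes N$, each $\theta\in H^0(C_{\bar F},N^{q-1})$ defines a $q^{-1}$-linear map
\[
\tau:E\to E,\qquad\tau(\sigma):=\cC^f(\theta\sigma).
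\]
Near $x$ we trivialize $\omega_C$ by $dz=dy$, and $N$ compatibly with $D$. For $\phi\in\bar F[[y]]$, write $[\phi]$ for the coefficient of $y^{q-1}$ in $\phi$.

We first choose $\theta$. By hypothesis $(q-1)(d-2g+1)\geq2g$, and this says that $\deg N^{q-1}-q>2g-2$. Hence $H^0(N^{q-1})\to\bar F[[y]]/(y^q)$ is surjective for every $x$. If $j\in J_x$, then $\sigma_j$ is a unit, so $\theta\mapsto[\theta\sigma_j]$ is a nonzero linear form. We may therefore choose $\theta$ with $[\theta\sigma_j]\neq0$ for all active $x$ and all $j\in J_x$.

Let $\eta\in\cT_q$. By~\eqref{polar}, over $x$ the section $\theta\cdot\eta s$ is a sum of terms $\phi\,\varpi^b\xi_j\,dy$ with $\phi\in\bar F[[y]]$ and $b>-1$. Recall that $\varpi^b=(y^b)^{q_x}$. There are three cases.

\emph{Case $q_x<q$.} Write $q_x=p^{f'}$. Then $\cC^{f'}(\phi\varpi^b\,dy)=y^b\,\cC^{f'}(\phi\,dy)$ is a regular form on $\tC$ over $x$, because $b>-1$. It stays regular under further applications of $\cC$. So $\val\tau(\eta s)>-1$.

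\emph{Case $q_x>q$.} Either $x$ is not active or $\eta(t_x)=0$, so only terms with $b\geq0$ occur. Since $\cC^f(\phi\varpi^b\,dy)=y^{bq_x/q}\,\cC^f(\phi\,dy)$, we get $\val\tau(\eta s)\geq0$.

\emph{Case $q_x=q$.} The same formula shows that, up to terms of nonnegative valuation,
\[
\tau(\eta s)=\sum_{j\in J_x}\bigl(-b_j\,\eta(t_x)\,[\theta\sigma_j]\bigr)^{1/q}\,y^{b_j-1}\,\xi_j^{1/q}.
\]
So $\val\tau(\eta s)>-1$. If $x$ is active, then by the choice of $\theta$ the valuation is nonnegative if and only if $\eta(t_x)=0$.

Thus $\tau(\eta s)\in U_q$, and $\tau(\eta s)\in U_{q/p}$ if and only if $\eta\in\cT_{q/p}$. We obtain an injective $q^{-1}$-linear map $\cT_q/\cT_{q/p}\to U_q/U_{q/p}$. As $\bar F$ is perfect, the inequality follows.
\end{proof}

\section{Related results}
Let $G=GL_n$ be split and let $p$ be arbitrary. The Hitchin base is $\cA_n=\bigoplus_{i=1}^nH^0(C,D^i)$. A point of it defines a spectral curve $Y$ in the total space of $D$, with
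\[
\chi(\cO_Y)=n(1-g)-\tfrac12n(n-1)d .
\]
If $Y$ is reduced with normalization $Y^\nu$, then $\delta(Y):=\chi(\cO_{Y^\nu})-\chi(\cO_Y)$. For $d>2g-2$ it follows that
\begin{equation}\label{additive}
\dim\cA_n-\delta(Y)=n(d+2-2g)-\chi(\cO_{Y^\nu}).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{GLn}]
Suppose that $p>n$. Then every reduced spectral curve is generically \'etale and tamely ramified over $C$. So it lies over $\cA^\heartsuit$, and by the Riemann--Hurwitz formula $\delta(Y)$ agrees with~\eqref{delta}. Since $h=n$, Theorem~\ref{main} applies.

Now suppose that $p\leq n$. We have $h^0(D^p)>h^0(D)$, so a general $b\in H^0(C,D^p)$ is not a $p$-th power. Then the spectral curve $Y_1$ with equation $\zeta^p=b$ is integral, with function field $k(C)^{1/p}$. Its normalization therefore has genus $g$. These curves form a family of dimension $pd+1-g$, whereas~\eqref{additive} gives
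\[
\dim\cA_p-\delta(Y_1)=pd+(2p-1)(1-g).
\]
So the dimension of the family exceeds $\dim\cA_p-\delta(Y_1)$ by $2(p-1)(g-1)$.

Let $Z\subset\cA_n$ be the family of curves $Y=Y_1\cup Y_2$, where $Y_2$ is a general spectral curve of degree $n-p$ (empty if $n=p$). Such $Y$ are reduced, and $\dim Z=pd+1-g+\dim\cA_{n-p}$. The right side of~\eqref{additive} is additive in $Y_1$ and $Y_2$, and $\delta(Y_2)\geq0$. Hence
\[
\codim Z\leq\delta(Z)-2(p-1)(g-1)<\delta(Z).\qedhere
\]
\end{proof}

\begin{rem}
For $n=p$ the counterexample consists of integral curves. For $n=p=2$ its Higgs fields are generically $\left(\begin{smallmatrix}0&b\\1&0\end{smallmatrix}\right)$, with $b$ a non-square in the nonperfect field $k(C)$. This is the matrix of the anisotropic unipotent element of $PGL_2$ discussed in~\cite[Sec.~3.2]{Uchiyama}.
\end{rem}

We end with the consequence for which $\delta$-regularity was introduced. Suppose that $G$ is semisimple, and that $(G,C,D)$ is defined over a finite field and satisfies the standing hypotheses of~\cite{Ngo}. Let $f:\cM^{\mathrm{ani}}\to\cA^{\mathrm{ani}}$ be the Hitchin fibration over the anisotropic locus, and let $n$ be its relative dimension. A subscript $\mathrm{st}$ denotes the \emph{stable part}, the summand on which the component group of the Picard stack acts trivially. We use two results of Ng\^o.
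\begin{enumerate}
\item \cite[Secs.~7.2 and~7.8]{Ngo} Let $Z$ be the support of a geometrically simple constituent of ${}^pH^i(Rf_*\bar{\mathbb Q}_\ell)_{\mathrm{st}}$. Then $\codim Z\leq\delta(Z)$. If equality holds, there are an open set $U$ meeting $Z$ and a nonzero local system on $U\cap Z$ whose extension by zero is a direct summand of $(R^{2n}f_*\bar{\mathbb Q}_\ell)_{\mathrm{st}}|_U$.
\item \cite[Sec.~6.5]{Ngo} The sheaf $(R^{2n}f_*\bar{\mathbb Q}_\ell)_{\mathrm{st}}$ is geometrically constant of rank one.
\end{enumerate}

\begin{prop}\label{support}
For every $i$, each geometrically simple constituent of ${}^pH^i(Rf_*\bar{\mathbb Q}_\ell)_{\mathrm{st}}$ has support equal to $\cA^{\mathrm{ani}}$.
\end{prop}
\begin{proof}
Let $Z$ be such a support. By Theorem~\ref{main}, equality holds in (1). By (2), a nonzero summand of the top direct image over $U$ is supported on all of $U$. So $Z$ contains $U$, and $Z=\cA^{\mathrm{ani}}$.
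\end{proof}

\end{document}
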